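\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\na}{\nabla}
\newcommand{\ns}{\nabla_{\!\Sigma}}
\newcommand{\p}{\partial}
\newcommand{\lec}{\lesssim}
\newcommand{\RR}{\mathbb R}
\newcommand{\DD}{\mathcal D}
\newcommand{\NN}{\mathcal N}
\newcommand{\RE}{\mathcal R}
\renewcommand{\d}{\,\mathrm d}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}

\begin{document}
\title{Global-in-time existence of free-surface 3D Euler flow\\ for an open set of expanding liquid shells}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove global existence for the three-dimensional incompressible Euler equations describing a bounded body of liquid in vacuum, without surface tension, for a nonempty set of irrotational data that is open in a Sobolev space. The data are thin shells around an arbitrary closed surface, moving with an expanding velocity field of arbitrary size. The diameter of the liquid grows like $t$, its thickness decays like $t^{-2}$, and its rescaled shape converges. As a consequence, every expanding spherical shell is nonlinearly stable under irrotational perturbations.
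\end{abstract}

\section{Introduction}
This paper concerns the long-time behavior of solutions of
\begin{equation}\label{euler}
\p_tu+(u\cdot\na)u+\na p=0,\qquad \div u=0
\end{equation}
in a bounded domain $\Omega(t)\subset\RR^3$ whose entire boundary is free. The boundary conditions are
\begin{equation}\label{bcs}
p=0\ \text{ on }\p\Omega(t),\qquad \p\Omega(t)\text{ is transported by }u.
\end{equation}
Uniform gravity can be removed by passing to a freely falling frame. The local theory requires the Rayleigh--Taylor condition
\begin{equation}\label{rt}
-\p_\nu p>0\quad\text{on }\p\Omega(t),
\end{equation}
where $\nu$ is the outward unit normal. For an irrotational flow we have $-\Delta p=|\na u|^2$, so \eqref{rt} follows from Hopf's lemma unless $u$ is constant.

Local existence in Sobolev spaces goes back to \cite{W1} for irrotational flows and to \cite{ChL,Lin,CS1} in general. The regularity was lowered to $H^{2.5+\delta}$ in \cite{WZZZ} in Eulerian variables. In Lagrangian variables this was done by Kukavica and O\.za\'nski \cite{KO}, under an extra assumption on the vorticity near the boundary; see also \cite{AKOT}. Ifrim, Pineau, Tataru, and Taylor \cite{IPTT} then proved Hadamard well-posedness at this regularity, together with a continuation criterion.

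Much less is known about large times. The global results for water waves, such as \cite{W2,GMS,IP,AD,DIPP,SSW}, treat an unbounded fluid and rely on the dispersion of small waves to infinity. A bounded body has no such mechanism. It may form a splash singularity \cite{CCFGG,CS2} or a collapsing cavity \cite{LY}, and near the equilibrium of a self-gravitating drop an extended but finite lifespan is known \cite{BMSW}. On the other hand, \eqref{euler}--\eqref{bcs} has explicit global solutions, among them Dirichlet's ellipsoids and radially symmetric shells \cite{O,LH,Si2}. Sideris \cite{Si1} showed that the diameter of a global solution with positive pressure must grow linearly. This raises the question of whether global existence can survive perturbations in a Sobolev space.

For a compressible gas, expansion does produce open sets of global solutions \cite{Se,G,HJ,SS,PHJ}, because the density and the pressure decay. A liquid cannot rarefy. It becomes thin as it spreads, and its Taylor coefficient $-\p_\nu p$ tends to zero. These are the two quantities that the local theory needs to be bounded from below.

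We show that thinning nevertheless leads to global existence. Theorem~\ref{thm_main} below applies to a thin shell around any closed surface, provided that the free flight of the surface remains embedded. Neither the velocity nor the curvature is assumed to be small, and no symmetry or analyticity is required. To our knowledge, this is the first class of global solutions for a bounded liquid body that is open in a Sobolev topology among irrotational data.

The proof follows the scheme of \cite{KO}, which combines div-curl, pressure, and tangential estimates. We use the good unknown of Alinhac \cite{Al}, as in \cite{MR}. Estimates that are uniform in the thickness are familiar from the shallow water regime \cite{AL}, and the comparison with free flight comes from \cite{Se,G,PHJ}. The main new point is that, in coordinates following the free flight, the energy of order $k$ grows at most like a power of $t$ whose exponent is \emph{independent of $k$}, although the domain and the Taylor coefficient degenerate. Since the deviation from free flight decays in $L^\infty$, interpolation closes the argument for large $k$.

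We do not treat rotational data. Vorticity tangent to the shell is stretched at the rate $t$, so the decay of $\na u$ proved below should not be expected for such data. We also do not treat drops homeomorphic to a ball, which flatten into sheets with a rim.

Section~\ref{sec_prelims} contains the statements and the coordinates. The main theorem is proved in Section~\ref{sec_proof}. In Section~\ref{sec_examples} we construct admissible data and prove the stability of spherical shells.

\section{Preliminaries}\label{sec_prelims}
\subsection{Expanding shells and the main theorem}
We take $t=1$ as the initial time and write $\tau=\log t$. Let $\Sigma\subset\RR^3$ be a smooth, closed, connected surface and let $U\colon\Sigma\to\RR^3$ be smooth. A free particle starting from $y\in\Sigma$ with velocity $U(y)$ is located at $y+(t-1)U(y)=tX(\tau,y)$, where
\[
X(\tau,y)=e^{-\tau}y+(1-e^{-\tau})U(y).
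\]
We call $(\Sigma,U)$ \emph{expanding} if $X(\tau,\cdot)$ is an embedding for every $\tau\in[0,\infty]$. For example, $\Sigma$ may be arbitrary and $U=\na\varphi|_\Sigma$, where $\varphi\in C^\infty(\RR^3)$ has a positive definite Hessian. Let $N(\tau,y)$ be a unit normal to $X(\tau,\Sigma)$, chosen continuously. For small functions $r^-<r^+$ on $\Sigma$ we set
\[
\mathcal S_\tau(r^-,r^+)=\{X(\tau,y)+\rho N(\tau,y):\ y\in\Sigma,\ r^-(y)<\rho<r^+(y)\}.
\]

\begin{thm}\label{thm_main}
There is an absolute integer $k$ with the following property. Given an expanding pair $(\Sigma,U)$ and $M\geq1$, there exist $\varepsilon_0,C>0$ such that the following holds for all $\varepsilon\leq\varepsilon_0$ and $s\geq k+4$.

Let $\Omega(1)=\mathcal S_0(r_0^-,r_0^+)$ with $r_0^\pm\in H^s(\Sigma)$, and let $u_0\in H^s(\Omega(1))$ satisfy $\div u_0=0$ and $\curl u_0=0$. Set $h_0=r_0^+-r_0^-$, and assume that for some $\delta_0>0$
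\begin{gather}
\|r_0^\pm\|_{C^k}+\|h_0/\delta_0\|_{C^k}+\|\delta_0/h_0\|_{L^\infty}+\|u_0\|_{C^k}<M,\label{data1}\\
\delta_0+\|r_0^\pm\|_{L^\infty}+\sup_{y\in\Sigma,\ r_0^-\leq\rho\leq r_0^+}|u_0(y+\rho N(0,y))-U(y)|<\varepsilon.\label{data2}
\end{gather}
Then \eqref{euler}--\eqref{rt} has a unique $H^s$ solution for all $t\geq1$. Moreover:
\begin{enumerate}
\item[(i)] $\Omega(t)=t\,\mathcal S_\tau(r^-,r^+)$, and there are $r_\infty,h_\infty\in C^6(\Sigma)$ with $\|r_\infty\|_{C^6}\leq C\varepsilon^{3/4}$ and $h_\infty\geq1/C$ such that
\[
\|r^\pm-r_\infty\|_{C^6}+\|t^3\delta_0^{-1}(r^+-r^-)-h_\infty\|_{C^6}\leq Ct^{-3/4}.
\]
\item[(ii)] In $\Omega(t)$ we have $|u-x/t|+|\na u|\leq C/t$ and $|\na p|\leq C\del�_0t^{-4}$. On $\p\Omega(t)$ we have $-\p_\nu p\geq C^{-1}\delta_0t^{-4}$.
\item[(iii)] Every particle path has the form $tv_\infty+x_\infty+O(\delta_0t^{-2})$ for some $v_\infty,x_\infty\in\RR^3$.
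\end{enumerate}
\end{thm}

Conditions \eqref{data1}--\eqref{data2} are open in $H^s$. The next statement shows that they can be met for every expanding pair compatible with irrotationality.

\begin{prop}\label{prop_data}
Let $(\Sigma,U)$ be expanding, and suppose that the one-form $U\cdot\mathrm dy$ on $\Sigma$ is closed. Let $g\in C^\infty(\Sigma)$ be positive. For every sufficiently small $\delta_0$ there is a smooth $u_0$ on $\mathcal S_0(0,\delta_0g)$ that satisfies the hypotheses of Theorem~\ref{thm_main}, with $M$ independent of $\delta_0$ and $\varepsilon=O(\delta_0)$.
\end{prop}

The choice $U(y)=y$ shows that every closed surface can be approximated in $C^6$ by limit shapes of global solutions. The theorem also applies to thick shells that become thin later.

\begin{cor}\label{cor_sphere}
Let $0<R_0<R_1$, $A>0$, and $s\geq k+4$. Every irrotational datum sufficiently close in $H^s$ to
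\[
\Omega=\{R_0<|x|<R_1\},\qquad u=Ax/|x|^3
\]
generates a solution that is global forward in time. After a rescaling and a shift of time, it satisfies (i)--(iii) with $\Sigma=\mathbb S^2$ and $U(y)=y$. The number $\varepsilon$ can be taken arbitrarily small if the datum is close enough.
\end{cor}

\subsection{Local theory}\label{sec_local}
We use two results of \cite{IPTT}, valid for $s>5/2$ and bounded connected domains.

First, a divergence-free $u_0\in H^s$ on a domain with $H^s$ boundary that satisfies \eqref{rt} generates a unique local solution. This solution is continuous in time with values in $H^s$ and depends continuously on the datum.

Second, a solution on a bounded interval $[t_0,T)$ continues past $T$ if the following hold uniformly on that interval: $-\p_\nu p$ is bounded below by a positive constant, the boundary is a graph of bounded $C^2$ norm in balls of a fixed radius, and $\|u\|_{W^{1,\infty}}$ is bounded. (The criterion in \cite{IPTT} requires less.)

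The condition $\curl u=0$ is preserved by the flow. Since $s\geq k+4$, all the derivatives used below are classical.

\subsection{Self-similar coordinates}
From now on $u$ and $p$ are regarded as functions of $\tau$ and $x/t$, and the latter variable is renamed $x$. Then
\begin{equation}\label{ss}
\DD u+\na p=0,\qquad \div u=0,\qquad\curl u=0,
\end{equation}
where $\DD$ is the material derivative associated with the velocity $u-x$. The rescaled domain $\mathcal S_\tau(r^-,r^+)$ is transported by this velocity. We set
\[
\delta=\delta_0e^{-3\tau}.
\]
Since $\div(u-x)=-3$, the flow preserves the measure $\delta^{-1}\mathrm dx$.

The embeddings $X(\tau,\cdot)$, $\tau\in[0,\infty]$, form a compact family. Hence $(y,\rho)\mapsto X+\rho N$ is a diffeomorphism for $|\rho|\leq\rho_0$, with $\rho_0$ and all bounds uniform in $\tau$. The $\tau$-derivatives of $X$ and $N$ are $O(e^{-\tau})$ in every $C^m$. We parametrize the fluid by $(y,z)\in\Sigma\times[0,1]$ through
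\[
\Phi=X+rN,\qquad r=r^-+zh,\qquad h=r^+-r^-,
\]
and we identify functions of $x$ with their compositions with $\Phi$. The operators $\na$, $\div$, and $\Delta$ always refer to $x$. The operator $\p_\tau$ and the tangential gradient $\ns=(Z_1,Z_2,Z_3)$ of $\Sigma\subset\RR^3$ act in the variables $(\tau,y,z)$. We call $\{z=0\}$ and $\{z=1\}$ the \emph{faces}.

Let $L(\tau,y,\rho)$ be the inverse transpose of $\mathrm d_y(X+\rho N)\colon T_y\Sigma\to N^\perp$, extended by zero on $(T_y\Sigma)^\perp$. Let $j(\tau,y,\rho)>0$ be the Jacobian of the same map. Both are evaluated at $\rho=r$. The chain rule gives
\begin{equation}\label{grad}
\na f=L\ns f+n\,Df,\qquad n=N-L\ns r,\qquad Df=h^{-1}\p_zf=N\cdot\na f.
\end{equation}
The volume element is $\mathrm dx=hj\d y\d z$, and the vector area element of a surface $z=\mathrm{const}$ is $nj\d y$.

Since $X+X_\tau=U$, we have $u-x-\Phi_\tau=W-r_\tau N$, where
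\begin{equation}\label{W}
W=u-U-r(N+N_\tau)=(u-x)-X_\tau-rN_\tau .
\end{equation}
Therefore
\begin{equation}\label{mat}
\DD=\p_\tau+B\cdot\ns+\beta D,\qquad B=L^TW,\qquad\beta=n\cdot W-r_\tau.
\end{equation}
The field $B$ is tangent to $\Sigma$, and the kinematic boundary condition says that $\beta=0$ on the faces.

Preservation of $\delta^{-1}\mathrm dx$ reads $\p_\tau(hj/\delta)+\div_\Sigma(hjB/\delta)+\p_z(j\beta/\delta)=0$. Integrating in $z$, we obtain
\begin{equation}\label{mass}
\mu_\tau+\div_\Sigma(\mu\bar B)=0,\qquad\text{where}\quad\mu=\frac h\delta\int_0^1j\d z,\qquad\bar B=\frac{\int_0^1jB\d z}{\int_0^1j\d z}.
\end{equation}

\subsection{Product and commutator estimates}
We write $Z^I$ for a product of $|I|$ of the fields $Z_i$, and set
\[
\|f\|_m^2=\sum_{|I|\leq m}\int_0^1\!\!\int_\Sigma|Z^If|^2\d y\d z,\qquad[f]_m=\max_{|I|\leq m}\sup|Z^If|,\qquad\|f\|=\|f\|_0.
\]
These norms contain no derivatives in $z$. For $|I|=m\geq 1$, the Gagliardo--Nirenberg inequalities on $\Sigma$ give
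\begin{align}
\|fg\|_m&\lec[f]_0\|g\|_m+\|f\|_m[g]_0,\label{prod}\\
\|Z^I(fg)-fZ^Ig\|&\lec[f]_1\|g\|_{m-1}+\|f\|_m[g]_0,\label{com1}\\
\|Z^I(fg)-fZ^Ig-gZ^If\|&\lec[f]_1\|g\|_{m-1}+\|f\|_{m-1}[g]_1.\label{com2}
\end{align}
They also give $\|F(f)\|_m\lec1+\|f\|_m$ for smooth $F$ and bounded $f$. All of these hold on each slice $z=\mathrm{const}$ as well. The commutator $[Z^I,\ns]$ is a tangential operator of order $|I|$ with no term of order zero. Finally,
\begin{equation}\label{trace}
\sup_z\|f(\cdot,z)\|_{H^m(\Sigma)}\lec\|f\|_m+\|\p_zf\|_m,\qquad\|f\|_{m-1}\leq\theta\|f\|_m+C_\theta\|f\|\quad(\theta>0).
\end{equation}
Since $r$ is affine in $z$, we have $\sup_z\|r(\cdot,z)\|_{H^m(\Sigma)}\lec\|r\|_m$.

\section{Proof of the main result}\label{sec_proof}
For now let $k\geq10$ be any integer; it is fixed in Section~\ref{sec_final}. By \eqref{data1}, there is $M_1=M_1(\Sigma,U,M)$ such that $[\mu]_6+[1/\mu]_0\leq M_1$ at $\tau=0$. Suppose that on $[0,\tau_*)$ the solution exists, its rescaled domain has the form $\mathcal S_\tau(r^-,r^+)$, and
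\begin{equation}\label{boot}
[W]_6+[r]_6\leq\theta,\qquad[\mu]_6+[1/\mu]_0\leq2M_1,\qquad\delta_0\leq\theta.
\end{equation}
The quantity that controls the system is
\[
\NN=1+\|u\|_k+\|r\|_k+\|\mu\|_{k-1}.
\]

\begin{prop}\label{prop_growth}
There is an absolute constant $K_1$, in particular independent of $k$, such that the following holds. If $\theta$ is sufficiently small in terms of $\Sigma,U,M,k$, then \eqref{data1} and \eqref{boot} imply
\[
\NN(\tau)\leq C_1e^{K_1\tau}\qquad\text{on }[0,\tau_*),
\]
where $C_1$ depends only on $\Sigma,U,M,k,\theta$.
\end{prop}

The proof occupies Sections~\ref{sec_divcurl}--\ref{sec_mass}. We must show that every term of top order either has an absolute coefficient or carries one of the small factors $W$ and $\delta$. We therefore distinguish between three kinds of constants.
\begin{itemize}
\item The constants $C$, and those implicit in $\lec$ and $O(\cdot)$, depend only on $\Sigma,U,M,k$. We take $\theta$ small compared with them.
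\item The constants $C_\theta$ may also depend on $\theta$.
\item The letter $K$ denotes any quantity of the form $K_0+Ce^{-\tau}$ with $K_0$ absolute. Sums and products of such quantities are bounded by quantities of the same form, and $C\theta\leq K$.
\end{itemize}
We write $f=O_2(a)$ if $\|f\|\lec a$; on a face the norm is that of $L^2(\Sigma)$. We also set
\[
\RE=\theta\NN+C_\theta .
\]

The definitions, \eqref{boot}, and \eqref{prod} give
\begin{equation}\label{basic}
\begin{gathered}
h\approx\delta,\qquad[h]_6\lec\delta,\qquad\|h/\delta\|_{k-1}+\|\delta/h\|_{k-1}+\|n\|_{k-1}\lec\NN,\\
[u-U]_6+[n-N]_5+[B]_6\lec\theta,\qquad\|W\|_k\lec1+\|u\|_k+\|r\|_k .
\end{gathered}
\end{equation}
By interpolation, we also have $\|u\|_{k-1}+\|r\|_{k-1}+\|W\|_{k-1}+\|B\|_{k-1}\lec\RE$.

\subsection{Div-curl estimates}\label{sec_divcurl}
The matrix $G=\na u$ is symmetric and trace-free. Such a matrix is determined by its restriction to a plane. Indeed, if $P$ is the orthogonal projection onto $n^\perp$, then
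\begin{equation}\label{plane}
G=GP+(GP)^T-PGP-\operatorname{tr}(GP)(I-P).
\end{equation}
The vectors $Z_i\Phi$ span $n^\perp$, uniformly, and $GZ_i\Phi=Z_iu$. Hence $G$ is a linear function of $\ns u$ whose coefficients are smooth in $(\tau,y,r,\ns r)$, with uniform bounds. Consequently
\begin{equation}\label{G1}
[G]_5\lec1,\qquad\|G\|_{k-1}\lec\NN .
\end{equation}

Next, $Z_i\Phi=Z_iX+O(\theta)$, $Z_iu=Z_iU+O(\theta)$, and $Z_iU=Z_iX+O(e^{-\tau})$. Thus $GP=P+O(\theta+e^{-\tau})$, and \eqref{plane} gives $G=I-3N\otimes N+O(\theta+e^{-\tau})$. Since $U$ is an immersion, we also have $|G|\geq1/C$ at all times. Together these imply
\begin{equation}\label{G2}
K^{-1}\leq|G|\leq K.
\end{equation}

By \eqref{W}, we have $\p_zW=h(GN-N-N_\tau)$. So $[\p_zW]_1\lec\delta$ and $\|\p_zW\|_{k-1}\lec\delta\NN$, and \eqref{trace} yields
\begin{equation}\label{Wtr}
\sup_z\|W\|_{H^{k-1}(\Sigma)}+\sup_z\|n\cdot W\|_{H^{k-1}(\Sigma)}\lec\min(\RE,\NN).
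\end{equation}
The function $r_\tau$ is affine in $z$ and equals $n\cdot W$ on the faces. Thus $r_\tau=O(\theta)$ and
\[
\beta=n\cdot W-(1-z)(n\cdot W)|_{z=0}-z(n\cdot W)|_{z=1}.
\]
Since $\p_zr=h$, we have $[\p_zn]_1\lec\delta$. It follows that
\begin{equation}\label{beta}
[\beta]_1\lec\delta,\qquad\|\beta\|_{k-1}\lec\RE.
\end{equation}

\subsection{Pressure estimate}
The pressure solves $-\Delta p=|G|^2$ and vanishes on the faces. We claim that
\begin{equation}\label{p1}
[\na p]_1\lec\delta,\qquad\|\na p\|_{k-1}\lec\delta\NN.
\end{equation}

Set $Y=(Y',Y'')=(\ns p,\delta^{-1}\p_zp)$. By \eqref{grad}, we have $\na p=TY$ with $TY=LY'+(\delta/h)nY''$. The equation for $p$ becomes
\begin{equation}\label{peq}
-\div_\Sigma(AY)'-\delta^{-1}\p_z(AY)''=f,\qquad A=\frac{hj}\delta T^TT,\qquad f=\frac{hj}\delta|G|^2.
\end{equation}
The matrix $A$ is uniformly positive definite on $T_y\Sigma\times\RR$. By \eqref{basic} and \eqref{G1},
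\[
[A]_5+[\p_zA]_4+[f]_5\lec1,\qquad\|A\|_{k-1}+\|T\|_{k-1}+\|f\|_{k-1}\lec\NN.
\]

Let $|I|\leq m\leq k-1$. We apply $Z^I$ to \eqref{peq}, multiply by $Z^Ip$, and integrate by parts. The function $Z^Ip$ vanishes on the faces, so the Poincar\'e inequality in $z$ gives $\|p\|_m\leq\delta\|Y\|_m$. Hence the terms that arise from commuting $Z^I$ with $\ns$ and $\div_\Sigma$ are bounded by $C\delta(\|AY\|_m+\|Y\|_m)\|Y\|_m$. Summing over $I$ and using that $\delta\leq\theta$ is small, we get
\begin{equation}\label{Y}
\|Y\|_m\lec\sum_{|I|\leq m}\|Z^I(AY)-AZ^IY\|+\delta\|f\|_m.
\end{equation}

For $m\leq5$ the sum is bounded by $C\|Y\|_{m-1}$, and it vanishes for $m=0$. By induction, $\|Y\|_5\lec\delta$. We have $\p_zY'=\delta\ns Y''$, and \eqref{peq} gives $\|\p_z(AY)''\|_4\lec\delta$. The last diagonal entry of $A$ is bounded below, so $\|\p_zY\|_4\lec\delta$. Now \eqref{trace} and the Sobolev embedding on $\Sigma$ give $[Y]_1\lec\delta$.

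For $m=k-1$, \eqref{com1} bounds the sum in \eqref{Y} by $C\|Y\|_{k-2}+C\delta\NN$. We interpolate the first term between $\|Y\|_{k-1}$ and $\|Y\|$ and absorb it. This gives $\|Y\|_{k-1}\lec\delta\NN$, and \eqref{p1} follows.

Next we identify the Hessian. Since $(\na^2p)Z_i\Phi=Z_i\na p=O(\delta)$, we have $(\na^2p)P=O(\delta)$. The matrix $\na^2p$ is symmetric with trace $-|G|^2$, and so
\begin{equation}\label{hess}
\na^2p=-|G|^2N\otimes N+O(\theta).
\end{equation}
In particular, $|\na^2p|\leq K$ and $K^{-1}\leq-D^2p\leq K$. On each normal segment, which has length $h$, the function $p$ is therefore uniformly concave and vanishes at both ends. Define $b=Dp$ on $z=0$ and $b=-Dp$ on $z=1$. Then
\begin{equation}\label{b}
K^{-1}h\leq b\leq Kh.
\end{equation}
On the faces $\na p=nDp$, so the rescaled Taylor coefficient equals $|n|b$.

\subsection{Time derivative of the pressure}
We show that on the faces
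\begin{equation}\label{Db}
|\DD b|\leq Kb.
\end{equation}
Differentiating \eqref{ss} gives $\DD G=G-G^2-\na^2p$. By \eqref{G2} and \eqref{hess},
\begin{equation}\label{DG}
|\DD G|\leq K.
\end{equation}
The function $\DD p$ vanishes on the faces. Since $\Delta(u-x)=0$, it satisfies
\[
\Delta\DD p=-\DD|G|^2+2(G-I):\na^2p.
\]
Hence $|\Delta\DD p|\leq K|G|^2=-K\Delta p$, where we used the lower bound in \eqref{G2}. The maximum principle gives $|\DD p|\leq Kp$, and therefore $|D\DD p|\leq Kb$ on the faces. Finally,
\[
\DD Dp=D\DD p-N\cdot(G-I)\na p+\DD N\cdot\na p,\qquad\DD N=N_\tau+B\cdot\ns N=O(e^{-\tau}+\theta),
\]
and $|\na p|\leq2b$ on the faces. This proves \eqref{Db}.

\subsection{Tangential estimates}
Fix $I$ with $|I|=k$, and define
\[
\zeta=Z^Ir,\qquad V=Z^Iu-\zeta Du,\qquad Q=Z^Ip-\zeta Dp.
\]
We first derive the equations satisfied by these unknowns.

\medskip\noindent\emph{Commutation with the gradient.}
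Apply $Z^I$ to $\p_zf=hDf$, and use $Z^Ih=hD\zeta$, \eqref{com2}, and \eqref{basic}. This gives
\begin{equation}\label{ZD}
Z^IDf=DZ^If-D\zeta\,Df+O_2\big(\|Df\|_{k-1}+\NN[Df]_1\big).
\end{equation}
By \eqref{com1}, on every slice,
\begin{equation}\label{Zn}
Z^In=-L\ns\zeta+O_2(\NN).
\end{equation}
Now apply $Z^I$ to \eqref{grad}. Since $Z_if=Z_i\Phi\cdot\na f$ and $Df=N\cdot\na f$, the norms of $\ns f$ and $Df$ are controlled by those of $\na f$ through \eqref{prod}. Using \eqref{com1}, \eqref{com2}, \eqref{ZD}, and \eqref{Zn}, we obtain
\begin{equation}\label{Zgrad}
\begin{split}
Z^I\na f&=\na Z^If-\na\zeta\,Df+O_2\big(\|\na f\|_{k-1}+\NN[\na f]_1\big)\\
&=\na(Z^If-\zeta Df)+\zeta\na Df+O_2\big(\|\na f\|_{k-1}+\NN[\na f]_1\big).
\end{split}
\end{equation}

For $f=p$ the error is $O_2(\delta\NN)$, by \eqref{p1}. Moreover, $\na Dp=(\na^2p)N+O(\delta)$. Thus
\begin{equation}\label{Zp}
Z^I\na p=\na Q+\zeta\na Dp+O_2(\RE),\qquad|\na Dp|\leq K.
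\end{equation}
For $f=u$ we take the trace in \eqref{Zgrad} and note that $\div Du=\div(GN)=G:\na N$ is bounded. Together with \eqref{G1} and \eqref{p1}, this gives
\begin{equation}\label{QdivV}
\|\div V\|\lec\NN,\qquad\|Q\|\lec\delta\NN.
\end{equation}

\medskip\noindent\emph{The kinematic condition.}
From \eqref{W} and $Du=GN$ we get
\begin{equation}\label{ZW}
Z^IW=V+\zeta(GN-N-N_\tau)+O_2(\RE).
\end{equation}
Next apply $Z^I$ to $\beta=n\cdot W-r_\tau$. By \eqref{Zn} and $[W]_0\leq\theta$, we have $W\cdot Z^In=-B\cdot\ns\zeta+O_2(\theta\NN)$. The intermediate terms are $O_2(\RE)$, by \eqref{com2} and \eqref{Wtr}. Hence
\begin{equation}\label{Zbeta}
Z^I\beta=n\cdot Z^IW-\p_\tau\zeta-B\cdot\ns\zeta+O_2(\RE).
\end{equation}
Both \eqref{ZW} and \eqref{Zbeta} hold on every slice. On the faces $\beta=0$ and $p=0$, so there
\begin{equation}\label{faces}
\DD\zeta=n\cdot V+c\,\zeta+O_2(\RE),\qquad Q=-\zeta Dp,
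\end{equation}
where $c=n\cdot(GN-N-N_\tau)$ satisfies $|c|\leq K$.

\medskip\noindent\emph{Commutation with $\DD$.}
We have $[B]_1\lec\theta$ and $\|B\|_{k-1}\lec\RE$, and \eqref{com1} gives $Z^IB=L^TZ^IW+O_2(\RE)$. Therefore \eqref{com2} yields
\[
Z^I(B\cdot\ns u)=B\cdot\ns Z^Iu+(L^TZ^IW)\cdot\ns u+O_2(\RE).
\]
Similarly, by \eqref{com2}, \eqref{G1}, \eqref{beta}, and \eqref{ZD},
\[
Z^I(\beta Du)=(Z^I\beta)Du+\beta DZ^Iu-\beta D\zeta\,Du+O_2(\RE).
\]
We add these two identities to $Z^I\p_\tau u=\p_\tau Z^Iu$ and insert \eqref{Zbeta}. By \eqref{grad}, the terms containing $Z^IW$ combine into $GZ^IW$. Thus
\begin{align*}
Z^I\DD u&=\DD Z^Iu-(\DD\zeta)Du+GZ^IW+O_2(\RE)\\
&=\DD V+\zeta\,\DD(GN)+GZ^IW+O_2(\RE).
\end{align*}
Combining this with \eqref{ss}, \eqref{G2}, \eqref{DG}, \eqref{Zp}, and \eqref{ZW}, we arrive at
\begin{equation}\label{Veq}
\DD V+\na Q=H+O_2(\RE),\qquad|H|\leq K(|V|+|\zeta|).
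\end{equation}

\medskip\noindent\emph{The energy.}
Define
\[
E_I=\frac1\delta\int|V|^2\d x+\frac1\delta\sum_{z=0,1}\int_\Sigma b\,\zeta^2j\d y,\qquad E=\sum_{|I|=k}E_I,
\]
where the first integral is over the rescaled fluid domain. Since $h\approx b\approx\delta$ and $\zeta$ is affine in $z$, interpolation gives
\begin{equation}\label{coer}
1+E^{1/2}\approx1+\|u\|_k+\|r\|_k.
\end{equation}
We need one comparison with a better constant. We have $\zeta^2\leq\zeta^2|_{z=0}+\zeta^2|_{z=1}$, and $j$ varies by at most a factor of $2$ along each normal segment. Hence the pointwise bound $h\leq Kb$ from \eqref{b} gives
\begin{equation}\label{zeta}
\frac1\delta\int\zeta^2\d x\leq KE_I.
\end{equation}

The flow preserves $\delta^{-1}\mathrm dx$. By \eqref{Veq} and \eqref{zeta},
\[
\frac{\mathrm d}{\mathrm d\tau}\,\frac1\delta\int|V|^2\d x\leq-\frac2\delta\int V\cdot\na Q\d x+KE_I+CE_I^{1/2}\RE.
\]
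The outward vector area element is $nj\d y$ on $z=1$ and $-nj\d y$ on $z=0$. By \eqref{faces}, we have $Q=b\zeta$ on $z=1$ and $Q=-b\zeta$ on $z=0$. So \eqref{QdivV} gives
\[
-\frac2\delta\int V\cdot\na Q\d x=-\frac2\delta\sum_{z=0,1}\int_\Sigma b\,\zeta\,(n\cdot V)\,j\d y+O(\delta\NN^2).
\]

On each face $\DD=\p_\tau+B\cdot\ns$, and so
\[
\frac{\mathrm d}{\mathrm d\tau}\,\frac1\delta\int_\Sigma b\zeta^2j\d y=\frac1\delta\int_\Sigma\Big(2\zeta\DD\zeta+\Big(3+\frac{\DD b}b+\frac{\DD j}j+\div_\Sigma B\Big)\zeta^2\Big)bj\d y.
\]
The coefficient of $\zeta^2$ is at most $K$, by \eqref{Db} and because $\DD j$ and $\div_\Sigma B$ are $O(e^{-\tau}+\theta)$. When we substitute \eqref{faces} for $\DD\zeta$, the terms containing $n\cdot V$ cancel those found above. Summing over $I$, we conclude that
\begin{equation}\label{E}
E'\leq KE+CE^{1/2}\RE+C\theta\NN^2.
\end{equation}

\subsection{Estimate of the mass density}\label{sec_mass}
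It remains to control $\mu$. Its norm enters \eqref{E} only through $\theta\NN$. By \eqref{basic} and \eqref{coer}, we have $[\bar B]_1\lec\theta$ and $\|\bar B\|_k\lec1+E^{1/2}$. We apply $Z^I$, $|I|\leq k-1$, to \eqref{mass}, multiply by $Z^I\mu$, and integrate. With \eqref{prod} and \eqref{com1} we get
\[
\frac{\mathrm d}{\mathrm d\tau}\|\mu\|_{k-1}^2\lec\theta\|\mu\|_{k-1}^2+\|\mu\|_{k-1}(1+E^{1/2}).
\]
Let $F=1+E+\kappa^2\|\mu\|_{k-1}^2$. The derivative of the last term is at most $C(\theta+\kappa)F$. We fix $\kappa>0$, independently of $\theta$, so that $C\kappa\leq1$. Then $\NN\approx F^{1/2}$, and \eqref{E} gives
\[
F'\leq(K+1+C\theta)F+C_\theta F^{1/2}\leq(K_0+3+Ce^{-\tau})F+C_\theta
\]
for small $\theta$, with $K_0$ absolute. By \eqref{data1}, we have $F(0)\lec1$. Gronwall's inequality proves Proposition~\ref{prop_growth} with $K_1=(K_0+3)/2$.

\subsection{Final estimates}\label{sec_final}
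\begin{proof}[Proof of Theorem~\ref{thm_main}]
We choose the parameters in the following order. First we fix an absolute integer $k\geq10$ so large that $\gamma=9/(k-1)$ satisfies
\begin{equation}\label{gamma}
\gamma(K_1+1)\leq1/4.
\end{equation}
Next we fix $\theta$ as in Proposition~\ref{prop_growth}; from now on the constants may depend on it. The number $\varepsilon_0\leq\theta$ is chosen last.

Interpolation between \eqref{data1} and \eqref{data2} gives $[W]_6+[r]_6\lec\varepsilon^{3/4}$ at $\tau=0$. So \eqref{boot} holds initially, with strict bounds on $W$, $r$, and $\mu$, and \eqref{rt} holds by \eqref{b}. Let $[0,\tau_*)$ be the maximal interval on which the solution exists, its domain has the form $\mathcal S_\tau(r^-,r^+)$, and \eqref{boot} holds.

We first bound $W$ in $L^\infty$. Consider a particle that starts above the point $y_0\in\Sigma$. Along its path, \eqref{ss} and \eqref{p1} give
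\[
x'=u-x,\qquad u'=O(\delta_0e^{-3\tau}).
\]
By \eqref{data2}, initially $x=y_0+O(\varepsilon)$ and $u=U(y_0)+O(\varepsilon)$. Solving these equations, we find
\begin{equation}\label{path}
u=U(y_0)+O(\varepsilon),\qquad u-x=e^{-\tau}\big(U(y_0)-y_0+O(\varepsilon)\big).
\end{equation}
Subtracting gives $x=X(\tau,y_0)+O(\varepsilon)$. Hence the current coordinates of the particle satisfy $|y-y_0|+|r|\lec\varepsilon$. Since $X_\tau(\tau,y)=e^{-\tau}(U(y)-y)$, the second formula in \eqref{W} and \eqref{path} yield
\[
[W]_0\lec\varepsilon e^{-\tau}.
\]

Now let $f$ be any of the functions $W(\cdot,z)$, $r^\pm_\tau$, and $\mu\bar B$ on $\Sigma$. Recall that $r^\pm_\tau=n\cdot W$ on the faces. Then $\|f\|_{L^\infty}\lec\varepsilon e^{-\tau}$, while $\|f\|_{H^{k-1}}\lec\NN$ by \eqref{Wtr} and \eqref{prod}. Proposition~\ref{prop_growth} and \eqref{gamma} give
\[
\|f\|_{C^7}\lec\|f\|_{H^9}\lec(\varepsilon e^{-\tau})^{1-\gamma}e^{\gamma K_1\tau}\leq\varepsilon^{3/4}e^{-3\tau/4}.
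\]
By \eqref{mass}, it follows that
\begin{equation}\label{decay}
[W]_6+[r_\tau]_6+[\mu_\tau]_6\lec\varepsilon^{3/4}e^{-3\tau/4}.
\end{equation}
We integrate in $\tau$. If $\varepsilon_0$ is small enough, then on $[0,\tau_*)$
\[
[W]_6+[r]_6\leq\theta/2,\qquad[\mu]_6+[1/\mu]_0\leq3M_1/2.
\]

Suppose that $\tau_*<\infty$. On $[0,\tau_*)$ the two faces are bounded in $C^6$, and $u$ and $\na u$ are bounded. By \eqref{basic} and \eqref{b}, the thickness and the Taylor coefficient are at least $\delta(\tau_*)/C$. The continuation criterion of Section~\ref{sec_local} extends the solution past $\tau_*$. By continuity, the faces remain graphs and \eqref{boot} remains valid slightly beyond $\tau_*$. This is a contradiction, so $\tau_*=\infty$.

By \eqref{decay}, the functions $r^\pm$ and $\mu$ converge in $C^6$ at the rate $e^{-3\tau/4}$. Since $h=\delta\mu/\int_0^1j\d z$, this gives (i). Returning to the original variables multiplies each gradient by $1/t$, so (ii) follows from \eqref{path}, \eqref{G2}, \eqref{p1}, and \eqref{b}. Finally, each particle has acceleration $O(\delta_0t^{-4})$, and integrating twice gives (iii).
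\end{proof}

\section{Examples}\label{sec_examples}
\begin{proof}[Proof of Proposition~\ref{prop_data}]
Near $\Sigma$, let $\pi$ be the nearest point projection and let $\rho$ be the signed distance. Let $\tilde u$ be the vector field corresponding to the closed one-form
\[
\pi^*(U\cdot\mathrm dy)+\mathrm d\sum_{m=1}^{k+1}\rho^m\,\varphi_m\circ\pi,\qquad\varphi_1=U\cdot N(0,\cdot).
\]
Then $\curl\tilde u=0$, and $\tilde u=U$ on $\Sigma$. For $m\geq2$, the Taylor coefficient of $\rho^{m-2}$ in $\div\tilde u$ is $m(m-1)\varphi_m$ plus an expression in $U,\varphi_1,\dots,\varphi_{m-1}$. So we may choose smooth functions $\varphi_m$ recursively such that $\div\tilde u=O(\rho^k)$.

On $\mathcal S_0(0,\delta_0g)$ solve $\Delta\psi=\div\tilde u$ with zero boundary values. A barrier quadratic in $\rho$ gives $|\psi|\lec\delta_0^{k+2}$. Also $|\na^m\div\tilde u|\lec\delta_0^{k-m}$ for $m\leq k$. After a dilation by $1/\delta_0$ the domain has uniformly smooth boundary, and the local Schauder estimates give $\|\psi\|_{C^{k+1}}\lec\delta_0$. The field $u_0=\tilde u-\na\psi$ has all the required properties.
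\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_sphere}]
We work in the original variables. The radial solution is
\[
u=A(t)\frac x{|x|^3},\qquad p=c(t)+\frac{A'(t)}{|x|}-\frac{A(t)^2}{2|x|^4},\qquad(R_i^3)'=3A\quad(i=0,1).
\]
The conditions $p(R_0)=p(R_1)=0$ determine $c$, and they say that $A^2(1/R_0-1/R_1)$ is constant. The volume $R_1^3-R_0^3$ is constant as well. Hence this solution is global forward in time, $A$ is increasing, $R_0\to\infty$, and $R_1/R_0\to1$. It satisfies \eqref{rt} by Hopf's lemma.

Fix a large time $t_0$. We rescale lengths by $R_0(t_0)$ and velocities by $R_0'(t_0)$, and we shift time so that $t_0$ becomes $1$. The state at that time is then
\[
\{1<|x|<1+\delta_0\},\qquad u=x/|x|^3,\qquad\delta_0=R_1(t_0)/R_0(t_0)-1.
\]
It satisfies \eqref{data1}--\eqref{data2} for $\Sigma=\mathbb S^2$ and $U(y)=y$, with an absolute $M$ and $\varepsilon=O(\delta_0)$. We choose $t_0$ so large that $\varepsilon$ is as small as desired, and in particular $\varepsilon\leq\varepsilon_0$.

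By continuous dependence, every irrotational datum sufficiently close in $H^s$ to the radial one generates a solution up to time $t_0$. At that time the rescaled solution satisfies the same strict inequalities, and Theorem~\ref{thm_main} applies.
\end{proof}

\end{document}
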